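\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Fluctuations of the maximum of stationary Gaussian fields and a criterion for tightness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to constants depending only on the dimension, the variance and all $L^p$ fluctuations of the maximum over the unit box of an arbitrary continuous isotropic Gaussian field on $\R^d$, $d\ge2$. If $K$ is the covariance, the variance has order $\sup_{0<|x|\le1/2}K(x)/\log(1/|x|)$. In particular, the recentered maxima of a family of such fields are tight if and only if the covariances grow at most logarithmically. The upper bound holds for every stationary field. We apply it to non-stationary log-correlated fields with a general variance profile, and to a Gumbel limit theorem that needs no assumption on the local behavior of the covariance.
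\end{abstract}

\section{Introduction}

\subsection*{Main result}

Let $(X^x:x\in\R^d)$ be a centered stationary Gaussian field with continuous sample paths and positive variance. Denote its covariance, spectral measure and maximum by
\[
K(x)=\Cov(X^0,X^x)=\int e^{i\xi\cdot x}\mu(d\xi),\qquad M=\max_{x\in[0,1]^d}X^x .
\]
The field is \emph{isotropic} if $K(x)$ depends only on the Euclidean norm $|x|$. The order of $\E M$ is given by the theorem of Dudley and Fernique \cite{fer}. We are interested in the order of $M-\E M$, which is often much smaller than the standard deviation of $X^0$. For $p\ge1$, set
\begin{equation}\label{UV}
V_p=\sup_{0<|x|\le1/2}\frac{K(x)}{p+\log(1/|x|)},\qquad
U_p=\sup_{R\ge0}\frac{\mu(\{|\xi|\le R\})}{p+\log(1+R)} .
\end{equation}
Both numbers are positive and finite. Our main result is the following.

\begin{thm}\label{main}
There exist constants $0<c,C<\infty$, depending only on $d$, with the following properties.

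(i) For all $p\ge1$,
\begin{equation}\label{moments}
c\,p\sqrt{U_p}\le\|M-\E M\|_{L^p}\le C\,p\sqrt{V_p}.
\end{equation}

(ii) For all $\lambda\ge0$,
\[
\P(M\ge\E M+\lambda)\le Ce^{-c\lambda/\sqrt{V_1}},\qquad \P(M\le\E M-\lambda)\le Ce^{-c\lambda^2/V_1}.
\]

(iii) Suppose that $d\ge2$ and $X$ is isotropic, or that $d=1$ and $K$ is nonincreasing on $[0,1/2]$. Then $V_p\le CU_p$, so the three quantities in \eqref{moments} have the same order. In particular,
\begin{equation}\label{variance}
c\sup_{0<|x|\le1/2}\frac{K(x)}{\log(1/|x|)}\le\Var M\le C\sup_{0<|x|\le1/2}\frac{K(x)}{\log(1/|x|)}.
\end{equation}
\end{thm}

Since the constants do not depend on the field, Theorem \ref{main} applies uniformly to families of fields. It identifies logarithmic correlation as the exact threshold for tightness.

\begin{cor}\label{tight}
Let $\{X_i\}$ be any family of fields as in Theorem \ref{main}(iii), with covariances $K_i$ and maxima $M_i$. There exist numbers $a_i$ such that $\{M_i-a_i\}$ is tight if and only if there is $A<\infty$ such that
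\begin{equation}\label{onesided}
K_i(x)\le A\log(1/|x|)\quad\text{for all $i$ and all }0<|x|\le1/2 .
\end{equation}
For arbitrary stationary fields, \eqref{onesided} remains sufficient, with $a_i=\E M_i$.
\end{cor}

Some hypothesis is needed in part (iii): for general stationary fields neither bound in \eqref{moments} is sharp (see Section 3.1).

We give two applications. The first concerns fields that are not stationary.

\begin{thm}\label{nonstat}
Let $A\ge1$, and let $F:[0,\infty)\to\R$ satisfy $F(0)=0$ and $A^{-1}(t-s)\le F(t)-F(s)\le A(t-s)$ for $s\le t$. For $\epsilon>0$, put $f(r)=F(\log_+(1/\max\{\epsilon,r\}))$. Let $Y$ be a continuous centered Gaussian field on $[0,1]^d$ such that
\[
\big|\Cov(Y^x,Y^y)-f(|x-y|)\big|\le A\ \text{ for all }x,y,\qquad \E(Y^x-Y^y)^2\le A\epsilon^{-1}|x-y|\ \text{ if }|x-y|\le\epsilon .
\]
There exist $\epsilon_0,c,C>0$, depending only on $A$ and $d$, such that, if $\epsilon\le\epsilon_0$, then $M_Y=\max Y$ satisfies
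\[
\P(M_Y\ge\E M_Y+\lambda)\le Ce^{-c\lambda},\qquad\P(M_Y\le\E M_Y-\lambda)\le Ce^{-c\lambda^2}\qquad\text{for all }\lambda\ge0 .
\]
\end{thm}

The case $F(t)=t$ is the class of fields studied by Acosta \cite{ac}. The second application treats the case in which the low frequencies contribute negligibly to \eqref{variance}.

\begin{thm}\label{gumbel}
Let $X_n$ be fields that are isotropic if $d\ge2$, and have nonincreasing covariance on $[0,\infty)$ if $d=1$. Let $\mu_n$ and $M_n$ be their spectral measures and maxima. If $\mu_n(\{|\xi|\le R\})=o(\Var M_n)$ for every fixed $R$, then $(M_n-\E M_n)/\sqrt{\Var M_n}$ converges in law to the Gumbel distribution with mean $0$ and variance $1$.
\end{thm}

The upper bound in Theorem \ref{main} is proved by contradiction, without locating $\E M$. Suppose that the right tail of the maximum over a box is nearly constant on a long interval $[t,t+L]$. We show that nearby, non-adjacent sub-boxes are then very unlikely to exceed $t$ together. So the probability of exceeding $t$ is nearly additive over sub-boxes, and the sub-boxes inherit the flat tail. By induction, the probability that a box exceeds $t$ is at most a constant times its volume. This is impossible, because a single point exceeds $t$ with positive probability. The induction needs a tail that is flat to the right of $t$ to be flat to the left of $t$ as well. We obtain this from the fact that the maximum of a stationary Gaussian field minus a paraboloid has a log-concave tail.

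Theorem \ref{main} and Corollary \ref{tight} are proved in Section 2, apart from three lemmas whose proofs are in the Appendix. Section 3 contains examples and the proofs of Theorems \ref{nonstat} and \ref{gumbel}.

Throughout, $c$ and $C$ are positive constants whose values may differ between occurrences, while numbered constants are fixed. Unless stated otherwise, they depend only on $d$. We write $a\asymp b$ for $cb\le a\le Cb$.

\subsection*{Related work}

Bramson and Zeitouni \cite{bz} proved tightness of the recentered maximum of the planar discrete Gaussian free field. Tightness along a subsequence had been shown in \cite{bdz}, and Ding \cite{d} then obtained tail bounds and a bounded variance. Acosta \cite{ac} proved tightness, with exponential tails, for continuous fields in any dimension whose covariance is logarithmic up to a bounded additive error. Under finer assumptions the maximum converges in law \cite{m,drz}. Particular non-logarithmic profiles are treated by Fels \cite{fels} and by Xie \cite{xie}. These proofs of tightness compute the centering up to a bounded error, and they need precise two-sided information on the covariance. Theorem \ref{main} needs only an upper bound, up to a constant factor. Unlike those works, it does not give the value of the centering.

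Chatterjee \cite{ch} developed a general approach to the variance of Gaussian maxima through hypercontractivity. Tanguy \cite{tan} used it to prove concentration for a fixed stationary process with nonincreasing covariance on a growing interval. This approach has not given a bounded variance for log-correlated fields. The classical limit theory on growing domains \cite{llr,pit} assumes an expansion of $K$ at the origin, together with Berman's condition $K(x)\log|x|\to0$. For slower decay, see Mittal and Ylvisaker \cite{my} and Li and Muirhead \cite{lm}. To our knowledge, no two-sided estimate such as \eqref{variance} was known for a general class of covariances.

Several ideas below come from earlier work. Tracking the flatness of a tail across generations is due to Bramson and Zeitouni \cite{bz2}, who did so for recursions on trees; see also Fang \cite{fang}. Their argument uses independence between subtrees, which is not available here. Lemma \ref{hazard} adapts the anti-concentration arguments of Nazarov \cite{naz} and of Chernozhukov, Chetverikov and Kato \cite{cck}. The use of Ehrhard's inequality for left tails follows Paouris and Valettas \cite{pv}. In Section 3.2 we absorb bounded covariance errors by a dilation, as in \cite{ac}.

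\section{Comparison between scales}

\subsection{Auxiliary estimates}

For a compact set $B$, write $M(B)=\max_{x\in B}X^x$. The letters $G,G_1,G_2,\dots$ denote standard Gaussian variables, independent of each other and of all fields. Their density is $\varphi$ and their distribution function is $\Phi$.

We use the inequalities of Slepian, Sudakov--Fernique, Borell and Dudley, as stated in Chapters 1 and 2 of \cite{at}. We also use Pr\'ekopa's theorem \cite{pre}: integrating a log-concave function over some of its variables gives a log-concave function. Finally, Ehrhard's inequality \cite{ehr} implies that, for a continuous Gaussian field $Z$ on a compact set,
\begin{equation}\label{ehrhard}
t\mapsto\Phi^{-1}\big(\P(\max Z\le t)\big)\quad\text{is concave.}
\end{equation}

The next three lemmas are proved in the Appendix. They hold for every stationary field.

\begin{lem}\label{parab}
For $h>0$, let $S_h=\max_{x\in\R^d}(X^x-h|x|^2)$. The function $t\mapsto\P(S_h>t)$ is log-concave.
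\end{lem}

For the maximum over a cube, Lemma \ref{parab} yields the following substitute for log-concavity.

\begin{lem}\label{flat}
For each $\eta\in(0,1)$ there is $C_\eta<\infty$, depending only on $\eta$ and $d$, with the following property. Let $Q=[0,r]^d$ and $u(t)=\P(M(Q)>t)$. If $u(t+L)\ge\eta\,u(t)$ for some $t\in\R$ and $L>0$, then
\[
u(t-b)\le C_\eta\,e^{C_\eta b/L}u(t)\qquad\text{for all }b\ge0 .
\]
\end{lem}

The third lemma bounds the rate at which a tail can decay.

\begin{lem}\label{hazard}
Let $B\subset[0,1]^d$ be compact and nonempty, and let $\ell\ge1$. If $t<t'$ and $\P(M(B)>t')\ge e^{-\ell}$, then
\[
\log\frac{\P(M(B)>t)}{\P(M(B)>t')}\le C\,\frac{t'-t}{\sqrt{U_\ell}} .
\]
\end{lem}

The tail $\P(M(B)>t)$ is positive for every $t$, and $U_\ell\ge U_1/\ell$. Hence Lemma \ref{hazard} shows that $y(t)=-\log\P(M(B)>t)$ is locally Lipschitz, with
\begin{equation}\label{lip}
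y'\le C\sqrt{(1+y)/U_1}\quad\text{a.e.}
\end{equation}
In particular, $M(B)$ has a density bounded by $C/\sqrt{U_1}$.

\subsection{The right tail}

For $k\ge0$, let $r_k=2^{-k}/(5d)$. A \emph{$k$-cube} is a set $r_k(z+[0,1]^d)$ with $z\in\Z^d$. Two $k$-cubes are \emph{partners} if their indices satisfy $2\le|z-z'|_\infty\le4$. If $k\ge1$ and $x,y$ lie in partner $k$-cubes, then
\begin{equation}\label{partners}
r_k\le|x-y|\le5\sqrt d\,r_k\le1/2 .
\end{equation}
Define
\[
u_k(t)=\P(M(Q)>t),\qquad w_k(t)=\max_{Q'}\P\big(M(Q)>t,\ M(Q')>t\big),
\]
where $Q$ is any $k$-cube and $Q'$ ranges over its partners. A union bound gives $u_0\le2^{dn}u_n$. We first prove a converse, with an error expressed through the $w_k$.

\begin{lem}\label{count}
There is $C_1\ge1$ such that, for all $n\ge1$ and $t\in\R$,
\[
2^{dn}u_n(t)\le C_1\Big(u_0(t)+\sum_{k=1}^n2^{dk}w_k(t)\Big).
\]
\end{lem}

\begin{proof}
Let $E\subset\Z^d$ be the set of indices of the $n$-cubes on which the maximum exceeds $t$. Its law is translation invariant. For $0\le k\le n$, put $s_k=2^{n-k}$, and call the sets $s_kz+\{0,\dots,s_k-1\}^d$, $z\in\Z^d$, \emph{$k$-blocks}. A $k$-block meets $E$ exactly when the maximum on the corresponding $k$-cube exceeds $t$.

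Order $\Z^d$ lexicographically. Call $z\in E$ a \emph{$k$-leader} if no larger $z'\in E$ satisfies $|z-z'|_\infty\le2s_k$. Every $(k-1)$-leader is a $k$-leader, and a $k$-block contains at most one $k$-leader. Let $\lambda_k=2^{dn}\P(0\text{ is a $k$-leader})$. Counting the leaders in a $0$-block gives $\lambda_0\le u_0(t)$.

If $z$ is a $k$-leader but not a $(k-1)$-leader, then some $z'\in E$ satisfies $2s_k<|z-z'|_\infty\le4s_k$. The $k$-blocks of $z$ and $z'$ correspond to partner cubes. Therefore the expected number of such $z$ in a given $k$-block is at most $9^dw_k(t)$. That is,
\[
\lambda_k-\lambda_{k-1}\le9^d2^{dk}w_k(t).
\]

Finally, suppose that $0\in E$, and let $z$ be the largest point of $E\cap\{-1,0,1\}^d$. Either $z$ is an $n$-leader, or $E$ contains a point $z'$ with $2\le|z'|_\infty\le3$. Hence
\[
u_n(t)\le3^d2^{-dn}\lambda_n+7^dw_n(t).
\]
The lemma follows by combining these bounds.
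\end{proof}

The next lemma is the only place where the upper bound on the covariance enters.

\begin{lem}\label{pair}
Let $s\ge0$, and suppose that $K(x-y)\le s^2$ whenever $x$ and $y$ lie in partner $k$-cubes. Then $w_k(t)\le4\,\E\big[u_k(t-sG)^2\big]$.
\end{lem}

\begin{proof}
Let $Q,Q'$ be partners, and let $X_1,X_2$ be independent copies of $X$. Define two fields on $Q\cup Q'$ by
\[
Z=\begin{cases}X+sG_1&\text{on }Q,\\X+sG_2&\text{on }Q',\end{cases}\qquad
\tilde Z=\begin{cases}X_1+sG&\text{on }Q,\\X_2+sG&\text{on }Q'.\end{cases}
\]
They have the same law on $Q$, and the same law on $Q'$. For $x\in Q$ and $y\in Q'$, their covariances are $K(x-y)$ and $s^2$, respectively. Slepian's Lemma gives $\P(\max Z\le t)\le\P(\max\tilde Z\le t)$. By inclusion--exclusion,
\[
\P\Big(\max_QZ>t,\ \max_{Q'}Z>t\Big)\le\P\Big(\max_Q\tilde Z>t,\ \max_{Q'}\tilde Z>t\Big)=\E\big[u_k(t-sG)^2\big].
\]
Restricting to the event $\{G_1,G_2\ge0\}$ shows that the left side is at least $\frac14\P(M(Q)>t,M(Q')>t)$.
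\end{proof}

We can now carry out the induction over scales.

\begin{prop}\label{key}
There exist $C_0<\infty$ and an integer $\ell_0\ge1$ such that, if $u_0(t)=e^{-\ell}$ with $\ell\ge\ell_0$, then
\[
u_0\big(t+C_0\sqrt{V_\ell}\big)<e^{-\ell-1}.
\]
\end{prop}

\begin{proof}
Let $L=C_0\sqrt{V_\ell}$ and suppose, to the contrary, that $u_0(t+L)\ge e^{-\ell-1}$. We show by induction that
\begin{equation}\label{induct}
2^{dn}u_n(t)\le2C_1e^{-\ell}\qquad\text{for all }n\ge0 .
\end{equation}
This is a contradiction, since $u_n(t)\ge\P(X^0>t)>0$ for every $n$.

The case $n=0$ is clear. Assume \eqref{induct} for all indices less than $n$, and let $1\le k\le n$. The induction hypothesis and a union bound give, respectively,
\begin{equation}\label{crude}
u_k(t)\le u_{k-1}(t)\le2^{d+1}C_1\,2^{-dk}e^{-\ell},\qquad u_k(t+L)\ge2^{-dk}e^{-\ell-1}.
\end{equation}
Thus Lemma \ref{flat} applies to $u_k$ with $\eta=(2^{d+1}eC_1)^{-1}$. Writing $C_2=C_\eta\ge1$, we obtain
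\[
u_k(t-b)\le C_2\,e^{C_2b_+/L}u_k(t)\qquad\text{for all }b\in\R .
\]
Note that $C_2$ depends only on $d$.

By \eqref{UV} and \eqref{partners}, Lemma \ref{pair} applies with $s^2=C_3V_\ell(\ell+k)$, for some $C_3$ depending only on $d$. Using $\E e^{aG_+}\le2e^{a^2/2}$, we get
\[
w_k(t)\le4C_2^2\,u_k(t)^2\,\E e^{2C_2sG_+/L}\le8C_2^2\,u_k(t)^2\exp\Big(\frac{2C_2^2C_3}{C_0^2}(\ell+k)\Big).
\]
Choose $C_0$ so that $2C_2^2C_3/C_0^2\le1/2$. Then \eqref{crude} implies
\[
\sum_{k=1}^n2^{dk}w_k(t)\le Ce^{-3\ell/2}\sum_{k\ge1}\big(e^{1/2}2^{-d}\big)^k\le C_4e^{-3\ell/2},
\]
because $e^{1/2}<2$. Choose $\ell_0$ so that $C_4e^{-\ell_0/2}\le1$. Lemma \ref{count} now gives \eqref{induct} for $n$.
\end{proof}

Let $q(\ell)=\inf\{t:u_0(t)\le e^{-\ell}\}$ and $m=q(\ell_0)$. Since $u_0$ is continuous, $u_0(q(\ell))=e^{-\ell}$. Proposition \ref{key} therefore gives
\begin{equation}\label{gap}
q(\ell+1)-q(\ell)\le C_0\sqrt{V_\ell}\qquad\text{for }\ell\ge\ell_0 .
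\end{equation}
It is immediate from \eqref{UV} that $V_\ell\le\max\{1,p/\ell\}V_p$. Summing \eqref{gap}, we find $q(j)\le m+C(p+j)\sqrt{V_p}$ for all integers $j\ge\ell_0$ and all $p\ge1$. The unit box is a union of $(5d)^d$ cubes of side $r_0$, so
\begin{equation}\label{right}
\P\Big(M>m+C(p+j)\sqrt{V_p}\Big)\le(5d)^de^{-j}\qquad\text{for all integers }j\ge\ell_0 .
\end{equation}

\subsection{The left tail}

The bound on the left tail follows from a single instance of \eqref{gap}.

\begin{prop}\label{left}
For all $\lambda\ge0$, we have $\P(M\le m-\lambda)\le\Phi\big(C-c\lambda/\sqrt{V_1}\big)$.
\end{prop}

\begin{proof}
By \eqref{ehrhard}, the function $g(t)=\Phi^{-1}(1-u_0(t))$ is concave. The numbers $g(m)<g(q(\ell_0+1))$ depend only on $\ell_0$. By \eqref{gap} and $V_{\ell_0}\le V_1$, the chord of $g$ over $[m,q(\ell_0+1)]$ has slope at least $c/\sqrt{V_1}$. Concavity gives $g(m-\lambda)\le g(m)-c\lambda/\sqrt{V_1}$. Since $M$ is at least the maximum over one $0$-cube, the proposition follows.
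\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part (ii) and the upper bound in part (i)]
Display \eqref{right} implies $\|(M-m)_+\|_{L^p}\le Cp\sqrt{V_p}$. Proposition \ref{left} implies
\[
\|(m-M)_+\|_{L^p}\le C\sqrt{pV_1}\le Cp\sqrt{V_p}.
\]
These give the upper bound in \eqref{moments}, and also $|\E M-m|\le C\sqrt{V_1}$. Part (ii) then follows from \eqref{right} with $p=1$ and from Proposition \ref{left}.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem \ref{main}, the lower bound in part (i)]
Choose $t_1<t_2$ with $\P(M>t_1)=e^{-1}$ and $\P(M>t_2)=e^{-2p}$. Lemma \ref{hazard}, with $\ell=2p$, gives
\begin{equation}\label{spread}
t_2-t_1\ge c(2p-1)\sqrt{U_{2p}}\ge c\,p\sqrt{U_p}.
\end{equation}
On one of the events $\{M\le t_1\}$ and $\{M>t_2\}$, we have $|M-\E M|\ge(t_2-t_1)/2$. Both events have probability at least $e^{-2p}$. Hence $\|M-\E M\|_{L^p}\ge e^{-2}(t_2-t_1)/2$.
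\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part (iii)]
In the isotropic case $\mu$ is rotation invariant. The Fourier transform of the uniform measure on the unit sphere is $O((1+|\xi|)^{-(d-1)/2})$. So, for $d\ge2$,
\[
|K(x)|\le C\int(1+|\xi||x|)^{-1/2}\mu(d\xi).
\]
If $d=1$ and $K$ is nonincreasing on $[0,x]$, then
\[
K(x)\le\frac1x\int_0^xK(y)\,dy=\int\frac{\sin(\xi x)}{\xi x}\,\mu(d\xi),
\]
which gives the same upper bound for $K(x)$. In both cases, a dyadic decomposition yields
\begin{equation}\label{dyadic}
K(x)\le C\sum_{j\ge0}2^{-j/2}\mu\big(\{|\xi|\le2^j/|x|\}\big).
\end{equation}
For $0<|x|\le1/2$, the right side is at most
\[
CU_p\sum_{j\ge0}2^{-j/2}\big(p+j+\log(1/|x|)\big)\le CU_p\big(p+\log(1/|x|)\big).
\]
Thus $V_p\le CU_p$. Display \eqref{variance} is the case $p=2$ of \eqref{moments}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tight}]
Condition \eqref{onesided} says that $V_1$ is bounded over the family. It is sufficient by Theorem \ref{main}(ii). Conversely, if $\{M_i-a_i\}$ is tight, then the gaps $t_2-t_1$ in \eqref{spread}, with $p=1$, are bounded. So $U_1$ is bounded, and so is $V_1$, by part (iii).
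\end{proof}

\section{Examples and applications}

\subsection{Examples}

\subsubsection*{Fields with a cutoff}

Fix $a>0$. Consider isotropic fields whose covariance lies between two fixed positive multiples of $(\log(1/\max\{\epsilon,|x|\}))^a$ for $|x|\le1/2$, where $\epsilon\le1/2$. By \eqref{variance}, the variance of the maximum has order $\max\{1,(\log(1/\epsilon))^{a-1}\}$. No regularity of the covariance is required between the two bounds.

\subsubsection*{A fixed field on a large box}

Let $X$ be isotropic, $d\ge2$. Applying Theorem \ref{main} to $x\mapsto X^{Tx}$ gives
\[
\Var M([0,T]^d)\asymp\sup_{0<|x|\le T/2}\frac{K(x)}{\log(T/|x|)}\asymp\sup_{R\ge0}\frac{\mu(\{|\xi|\le R\})}{\log(2+RT)} .
\]
As $T\to\infty$, this is always at least of order $1/\log T$. It has exactly that order if $K(x)=O(1/\log|x|)$ at infinity.

Under Berman's condition $K(x)\log|x|\to0$, averaging $K$ against a Gaussian kernel of width $T/R$ shows that $\mu(\{|\xi|\le R/T\})=o(1/\log T)$. So Theorem \ref{gumbel} gives a Gumbel limit, whatever the behavior of $K$ near the origin.

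\subsubsection*{Random Fourier series}

Let $a_1\ge a_2\ge\dots\ge0$, and suppose that
\[
X^x=\sum_{k\ge1}a_k\big(G_{2k-1}\cos2\pi kx+G_{2k}\sin2\pi kx\big)
\]
is continuous and nonzero. Summation by parts gives $K(x)\le2\sum_{k\le1/|x|}a_k^2$ for $0<|x|\le1/2$. Hence $V_p\le CU_p$, and
\[
\Var M\asymp\sup_{n\ge1}\frac{a_1^2+\dots+a_n^2}{\log(n+1)} .
\]

Monotonicity cannot be dropped. Take $n$ terms with unit coefficients and frequencies $L,L^2,\dots,L^n$, and let the integer $L$ tend to infinity. The phases fill out the $n$-dimensional torus, so $M$ tends to a sum of $n$ independent Rayleigh variables, although $U_1\to0$. Thus the lower bound in \eqref{moments} is not sharp in general. Neither is the upper bound: replacing $X^x$ by $X^{2x}$ in a Fourier series leaves $M$ unchanged, but makes $V_1$ comparable to $K(0)$.

\subsection{Non-stationary log-correlated fields}

In this subsection, constants depend on $A$ and $d$.

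\begin{proof}[Proof of Theorem \ref{nonstat}]
Let $X$ be the isotropic field with covariance $K(x)=\kappa(|x|)$, where
\[
\kappa(r)=\int_0^{\log(1/\epsilon)}\exp(-e^sr)\,dF(s).
\]
This is a mixture of positive definite kernels. The function $\kappa$ is Lipschitz with constant $A/\epsilon$, so $X$ has a continuous version. Splitting the integral at $s=\log(1/r)$ gives $|\kappa-f|\le C$. The function $\gamma(r)=2(\kappa(0)-\kappa(r))$ is increasing and concave, and $\E(X^x-X^y)^2=\gamma(|x-y|)$.

Let $m=\E M([0,1]^d)$. For each fixed $a>0$, the field $x\mapsto X^{ax}$ has $V_1$ bounded in terms of $a$, $A$ and $d$. Theorem \ref{main}(ii) and union bounds therefore give
\begin{equation}\label{cubes}
\E M([0,a]^d)\ge m-C_a,\qquad\P\big(M([0,a]^d)\ge m+\lambda\big)\le C_ae^{-c_a\lambda}\quad(\lambda\ge0).
\end{equation}

Partition $\R^d$ into half-open cells of side $\epsilon/d$, and let $[x]\in(\epsilon/d)\Z^d$ be the lower corner of the cell of $x$. Put $\hat X^x=2X^x-X^{[x]}$. There is a constant $B$ such that both $Z=Y$ and $Z=\hat X$ satisfy, on $[0,1]^d$,
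\begin{equation}\label{class}
\begin{gathered}
\Var Z^x\le\kappa(0)+B,\qquad\big|\E(Z^x-Z^y)^2-\gamma(|x-y|)\big|\le B,\\
\E(Z^x-Z^y)^2\le B\epsilon^{-1}|x-y|\quad\text{if }[x]=[y].
\end{gathered}
\end{equation}
For $Y$ this follows from the hypotheses. For $\hat X$ it follows from the Lipschitz bound on $\kappa$, which shows that $\Cov(X^x-X^{[x]},X^y)$ is bounded.

Since $F$ increases at rate at least $1/A$, there is a constant $\delta\in(0,1)$ such that, when $\epsilon\le\delta$,
\begin{equation}\label{dilate}
\gamma\big(\max\{r,\epsilon\}/\delta\big)\ge\gamma(r)+B\qquad\text{for }0\le r\le\delta .
\end{equation}
By concavity, this also gives $\gamma(r/\delta)\ge Br/\epsilon$ for $r\le\epsilon$. We take $\epsilon_0=\delta$.

\begin{claim}\label{upperclaim}
For $Z=Y$ and for $Z=\hat X$, we have $\E\big(\sup_{[0,1]^d}Z-m-\lambda\big)_+\le Ce^{-c\lambda}$ for all $\lambda\ge0$.
\end{claim}

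\begin{proof}
Let $\tau(x)=(x+d\,[x])/\delta$. If $[x]=[y]$, then $|\tau(x)-\tau(y)|=|x-y|/\delta$. Otherwise, $|\tau(x)-\tau(y)|\ge\max\{|x-y|,\epsilon\}/\delta$, because corresponding coordinates of $x-y$ and $[x]-[y]$ never have opposite signs.

Let $Q\subset[0,1]^d$ be a cube of side $\delta/d$. By \eqref{class} and \eqref{dilate}, the variances and the mean square increments of $Z$ on $Q$ are at most those of $X^{\tau(x)}+\sqrt B\,G$. Adjoin to both fields one more coordinate, equal to the constant $m+\lambda$. The Sudakov--Fernique inequality, which allows equal nonzero means, gives
\[
\E\Big(\sup_QZ-m-\lambda\Big)_+\le\E\Big(M\big([0,(d+1)/\delta]^d\big)+\sqrt B\,G-m-\lambda\Big)_+ .
\]
The right side is at most $Ce^{-c\lambda}$ by \eqref{cubes}. Summing over a bounded number of cubes $Q$ proves the claim.
\end{proof}

We next bound $\E M_Y$ from below. Let $Q=[0,\delta/d]^d$ and $\Gamma=Q\cap(\epsilon/d)\Z^d$. Evaluating $\hat X$ at a maximizer of $X$ on $Q$ gives $\sup_Q\hat X\ge2M(Q)-M(\Gamma)$. By \eqref{cubes} and Claim \ref{upperclaim},
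\[
\E M(\Gamma)\ge2\,\E M(Q)-\E\sup_Q\hat X\ge m-C .
\]
For distinct $x,y\in\Gamma$, displays \eqref{class} and \eqref{dilate} give
\[
\E\big(Y^{(d/\delta)x}-Y^{(d/\delta)y}\big)^2\ge\gamma\big(\max\{|x-y|,\epsilon\}/\delta\big)-B\ge\gamma(|x-y|).
\]
The Sudakov--Fernique inequality yields $\E M_Y\ge\E M(\Gamma)\ge m-C$.

Together with Claim \ref{upperclaim}, this proves the bound on the right tail, and also $\E|M_Y-\E M_Y|\le C$. By Markov's inequality, there is a constant $C'$ such that the distribution function of $M_Y$ is at most $1/4$ at $\E M_Y-C'$ and at least $3/4$ at $\E M_Y+C'$. The bound on the left tail follows from \eqref{ehrhard}, as in Proposition \ref{left}.
\end{proof}

\subsection{The Gumbel limit}

\begin{proof}[Proof of Theorem \ref{gumbel}]
Normalize so that $\Var M_n=1$. Then $U_1\asymp V_1\asymp1$ by Theorem \ref{main}. Display \eqref{dyadic} bounds $|K_n|$; when $d=1$ this is because a covariance that is nonincreasing on $[0,\infty)$ is nonnegative. By the hypothesis and dominated convergence,
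\[
\sup_{|x|\ge\delta}|K_n(x)|\to0\qquad\text{for every }\delta>0 .
\]

Put $Z_n=X_n-\E M_n$. The maxima of $Z_n$ over finitely many disjoint cubes, each of side at most $1$, are asymptotically independent. To see this, apply Slepian's Lemma as in Lemma \ref{pair}, with $s\to0$, once as written and once with the roles of the common and the independent Gaussian variables exchanged. The added variables are negligible, because the maxima have uniformly bounded densities by \eqref{lip}.

Pass to a subsequence along which, for every $k\ge0$, the probability $\P(\max_{[0,2^{-k}]^d}Z_n>t)$ converges to a continuous function $v_k(t)$. By \eqref{lip}, $v_0$ is everywhere positive. By Theorem \ref{main}(ii), it decays exponentially. A union bound shows that $2^{dk}v_k$ increases with $k$; call its limit $\Lambda$.

For $k\ge1$, the unit box contains $2^{d(k-1)}$ disjoint cubes of side $2^{-k}$. So asymptotic independence gives $\Lambda\le-2^d\log(1-v_0)$. Fix $t$ with $v_0(t)<1$. The ratio $v_k(t+1)/v_k(t)$ is at least $v_0(t+1)/\Lambda(t)>0$ for every $k$. Lemma \ref{flat} then shows that $\Lambda$ is finite everywhere.

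Now let $D$ be a finite union of dyadic cubes, and let $g$ be a function that is constant on the interior of each of them. Cut $D$ into cubes of side $2^{-k}$, and remove from each one the dyadic cubes of side $2^{-j}$ that touch its boundary. In the limit $n\to\infty$, the removed cubes change the probabilities involved by $O(2^{k-j})$, since $v_j\le2^{-dj}\Lambda$. The remaining cubes are disjoint. Letting $n$, then $j$, then $k$ tend to infinity, we obtain
\begin{equation}\label{poisson}
\P(Z_n\le g\text{ on }D)\to\exp\Big(-\int_D\Lambda(g(x))\,dx\Big).
\end{equation}
In particular $1-v_k=\exp(-2^{-dk}\Lambda)$, so $\Lambda$ is positive and continuous. It remains to show that $\log\Lambda$ is affine.

By \eqref{ehrhard}, the function $\Phi^{-1}(\exp(-2^{-dk}\Lambda))$ is concave for every $k$. Let $b_\epsilon=\Phi^{-1}(1-\epsilon)$. For fixed $y>0$, we have $\Phi^{-1}(e^{-\epsilon y})=b_\epsilon-(\log y+o(1))/b_\epsilon$ as $\epsilon\to0$. Letting $k\to\infty$, we conclude that $\log\Lambda$ is convex.

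Next, approximate $t+h|x|^2$ by step functions in \eqref{poisson}, and control distant cubes by Theorem \ref{main}(ii). This gives
\[
\P\Big(\max_{x\in\R^d}\big(Z_n^x-h|x|^2\big)>t\Big)\to1-\exp\big(-h^{-d/2}\tilde\Lambda(t)\big),\qquad\tilde\Lambda(t)=\int_{\R^d}\Lambda(t+|x|^2)\,dx .
\]
By Lemma \ref{parab}, the limit is log-concave in $t$. Multiplying by $h^{d/2}$ and letting $h\to\infty$ shows that $\tilde\Lambda$ is log-concave. On the other hand, the convexity of $\log\Lambda$ and the Cauchy--Schwarz inequality give, for $a>0$,
\[
\tilde\Lambda(t)\le\int\sqrt{\Lambda(t-a+|x|^2)\,\Lambda(t+a+|x|^2)}\,dx\le\sqrt{\tilde\Lambda(t-a)\,\tilde\Lambda(t+a)}\le\tilde\Lambda(t).
\]
Equality holds throughout. By continuity, $\Lambda(t)^2=\Lambda(t-a)\Lambda(t+a)$ for all $t$ and $a$, so $\log\Lambda$ is affine.

Thus every subsequential limit of $M_n-\E M_n$ is a Gumbel law. By Theorem \ref{main}(ii), it has mean $0$ and variance $1$, which determines it.
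\end{proof}

\section{Appendix}

This section contains the proofs of the three lemmas of Section 2.1.

\begin{proof}[Proof of Lemma \ref{parab}]
By Borell's Inequality and the Borel--Cantelli Lemma, $X^x-h|x|^2\to-\infty$ a.s.\ as $|x|\to\infty$. So the maximum is attained. Let $\delta>0$, let $\omega$ be uniform on $[0,\delta)^d$ and independent of $X$, and set
\[
S^\delta=\max_{x\in\omega+\delta\Z^d}\big(X^x-h|x|^2\big).
\]
We have $S^\delta\le S_h$, and $S^\delta\to S_h$ as $\delta\to0$ by continuity. Hence $\P(S^\delta>t)\to\P(S_h>t)$, and it suffices to treat $S^\delta$.

By stationarity, $S^\delta$ has the law of $\max_{z\in\delta\Z^d}(X^z-h|z+\omega|^2)$. Given $X$, ties in this maximum occur only when $\omega$ lies in a countable union of hyperplanes. So the maximizer $z$ is a.s.\ unique. Decompose according to $z$, translate the field by $z$, and put $v=z+\omega$. The sum over $z$ and the integral over $\omega$ combine into an integral over $\R^d$:
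\[
\P(S^\delta>t)=\delta^{-d}\int_{\R^d}\P\Big(X^0>t+h|v|^2,\ \ X^y-X^0\le h|y|^2+2h\,y\cdot v\ \text{ for all }y\in\delta\Z^d\Big)\,dv .
\]
The conditions inside the probability define a convex set of triples $(X,v,t)$. If only finitely many $y$ are kept, the relevant values of $X$ are a linear image of a standard Gaussian vector. Pr\'ekopa's theorem then shows that the integral is log-concave in $t$. We restore the remaining conditions by dominated convergence, using $\int\P(X^0>t+h|v|^2)\,dv<\infty$. Log-concavity is preserved under pointwise limits.
\end{proof}

\begin{proof}[Proof of Lemma \ref{flat}]
By rescaling space, we may assume that $Q=[0,1]^d$. Constants in this proof depend on $\eta$ and $d$. We have $|x|^2\le d$ on $Q$. Also, the shell $\{j\le|x|_\infty\le j+1\}$ is a union of at most $C(j+1)^{d-1}$ unit cubes. Therefore, for all $h>0$ and $s\in\R$,
\begin{equation}\label{sandwich}
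u(s+dh)\le\P(S_h>s)\le C\sum_{j\ge0}(j+1)^{d-1}u(s+hj^2).
\end{equation}

We choose $h$ so that both bounds are useful near $t$. Fix an integer $J$ with $J^2\ge4d$ and $J^{-d-1}<\eta$. Call $h$ \emph{admissible} if
\[
u(t+hj^2)\le j^{-d-1}u(t)\qquad\text{for all integers }j\ge J .
\]
All large $h$ are admissible, by Borell's Inequality. No $h\le L/J^2$ is admissible, since then $u(t+hJ^2)\ge\eta\,u(t)$. Hence there is an admissible $h>L/J^2$ such that $h/2$ is not admissible.

Since $h$ is admissible, the upper bound in \eqref{sandwich} gives
\begin{equation}\label{atT}
\P(S_h>t)\le Cu(t).
\end{equation}
Since $h/2$ is not, there is $j\ge J$ with $u(t+hj^2/2)>j^{-d-1}u(t)$. As $d\le j^2/4$, the lower bound in \eqref{sandwich} and \eqref{atT} give
\[
\P(S_h>t+hj^2/4)\ge u(t+hj^2/2)\ge c\,j^{-d-1}\,\P(S_h>t).
\]

The function $\psi(s)=-\log\P(S_h>s)$ is convex, by Lemma \ref{parab}. By the last display, its chord over $[t,t+hj^2/4]$ has slope at most
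\[
\frac{4\log(Cj^{d+1})}{hj^2}\le\frac Ch .
\]
Hence $\psi(t)-\psi(t-b)\le Cb/h$ for all $b\ge0$. Using \eqref{sandwich} and \eqref{atT} once more, we obtain
\[
u(t-b)\le\P(S_h>t-b-dh)\le e^{C(b+dh)/h}\,\P(S_h>t)\le Ce^{Cb/h}u(t).
\]
Since $1/h<J^2/L$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{hazard}]
Suppose first that $B$ is finite. Fix $R$ with $s^2=\mu(\{|\xi|\le R\})>0$. On $B$, we may write $X=Y+W$, where $Y$ and $W$ are independent and $Y$ has spectral measure $\mu$ restricted to $\{|\xi|\le R\}$. Then $\Var Y^x=s^2$ and $\E(Y^x-Y^y)^2\le s^2R^2|x-y|^2$. Dudley's bound gives
\[
\E Y^*\le Cs\sqrt{1+\log(1+R)},\qquad\text{where }Y^*=\max_BY .
\]

Condition on $W$. Let $x^*$ be the maximizer of $X$ on $B$, with ties broken by a fixed order. For $x\in B$, write $Y^y=\rho_yY^x+\tilde Y^y$, where $\tilde Y$ is independent of $Y^x$. The variances are equal, so $\rho_y\le1$. Consequently,
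\[
H_x(v)=\P(x^*=x\mid Y^x=sv,\ W)
\]
is nondecreasing in $v$. The conditional density of $M(B)$ at $t$ equals $s^{-1}\sum_x\varphi(v_x)H_x(v_x)$, where $v_x=(t-W^x)/s$. Since $\varphi(v)\le\int_v^\infty z_+\varphi(z)\,dz$ for all $v\in\R$, this density is at most
\[
\frac1s\sum_x\int_{v_x}^\infty z_+\varphi(z)H_x(z)\,dz=\frac1{s^2}\,\E\big[(Y^{x^*})_+\,;\,M(B)>t\ \big|\ W\big].
\]
Averaging over $W$, we see that the density of $M(B)$ at $t$ is at most $s^{-2}\E[(Y^*)_+;M(B)>t]$.

Let $a=\E Y^*+s\sqrt{2\ell}$. Borell's Inequality gives $\E(Y^*-a)_+\le se^{-\ell}$. So, whenever $\P(M(B)>t)\ge e^{-\ell}$, the density at $t$ is at most
\[
\frac{a+s}{s^2}\,\P(M(B)>t)\le C\,\frac{\sqrt{\ell+\log(1+R)}}{s}\,\P(M(B)>t).
\]
Integrating over $[t,t']$ and optimizing over $R$ proves the lemma for finite $B$.

For compact $B$, take finite sets $B_n$ increasing to a dense subset of $B$. Then $\P(M(B_n)>t)$ increases to $\P(M(B)>t)$ for every $t$. Apply the finite case with $\ell+1$ in place of $\ell$, use $U_{\ell+1}\ge U_\ell/2$, and let $n\to\infty$.
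\end{proof}

\end{document}
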